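\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\title[Free-by-polycyclic groups]{Residual finiteness of finitely generated free-by-polycyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every finitely generated extension of a free group, of any rank, by a virtually polycyclic group is residually finite. It is moreover virtually residually $p$ for every prime $p$, and good in the sense of Serre.
\end{abstract}

\maketitle

\section{Introduction}

Residual finiteness is easily lost in group extensions, especially when the kernel is not finitely generated, and there are few general results in the positive direction.
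Two of them are classical.
The first, due to Hall \cite{Hall59} for nilpotent quotients and to Jategaonkar \cite{Jat} and Roseblade \cite{Ros73,Ros76} in general, says that finitely generated abelian-by-polycyclic groups are residually finite.
The second, proved by Baumslag \cite{Bau71} in 1971, says that finitely generated free-by-cyclic groups are residually finite.

These two theorems leave open the question of whether a finitely generated group with a free kernel and a polycyclic quotient is residually finite.
The purpose of this paper is to answer it affirmatively (see Theorem \ref{ThmMain}).
We know of no earlier answer, even when the quotient is $\Z^2$.

We call a group $G$ \emph{free-by-polycyclic} if it has a free normal subgroup $K$ such that $G/K$ is virtually polycyclic.
The rank of $K$ is arbitrary, and the difficulty lies in the case where it is infinite.
A group is \emph{residually finite} (resp.\ \emph{residually $p$}) if each non-trivial element has non-trivial image in some finite group (resp.\ finite $p$-group).
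We prove that a finitely generated free-by-polycyclic group has, for every prime $p$, a finite index subgroup which is residually $p$.
The finite generation of $G$ cannot be omitted, even for cyclic quotients (see Baumslag \cite{Bau72}).

Most of the work that followed \cite{Bau71} keeps the quotient cyclic.
Certain free products were allowed as kernels by B.~Baumslag--Gupta--Levin \cite{BGL}, and parafree groups by Wong \cite{Wong}.
Borisov--Sapir \cite{BoSa} treated mapping tori of injective endomorphisms.
More recently, Linton \cite{Lin} showed that every finitely generated free-by-cyclic group is a retract of one whose kernel has finite rank, and Dahmani--Hughes--Kudlinska--Touikan \cite{DHKT} showed that these groups are conjugacy separable.
Beyond cyclic quotients, Boler \cite{Bol} studied the Hopf property, which is weaker than residual finiteness, for finitely generated free-by-nilpotent groups.
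We note that limit groups are free-by-nilpotent (see Kochloukova \cite{Koc}), so they also belong to the class considered here.

Baumslag's argument uses the structure of modules over a principal ideal domain, which is not available for larger quotients.
We do not try to describe the action of $G$ on $K$.
Instead, we show that every homomorphism from $K$ to a finite $p$-group can be approximated by homomorphisms that come from finite quotients of $G$.
These are built one central extension at a time, as in the cohomological characterization of free pro-$p$ groups (see Serre \cite[I.4.2]{Ser}) and in the theorem of Stallings \cite{Sta} on central series.
The main point is that each step takes place in a finitely generated abelian-by-polycyclic group, where the theorem of Jategaonkar and Roseblade applies.
The argument uses little about $K$, and it also covers parafree kernels and residually $p$ kernels with $H_2(K;\F_p)=0$ (see Theorem \ref{ThmGeneral}).

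In Section \ref{Sec4} we prove that finitely generated free-by-polycyclic groups are good and virtually cohomologically $p$-complete.
Jankiewicz--Schreve \cite{JaSc} obtained these properties, together with virtual residual $p$-finiteness, for algebraically clean graphs of free groups.
In Section \ref{Sec5} we prove that their polycyclic subgroups are separable, which for abelian subgroups of free-by-cyclic groups can be found in Hughes--Kudlinska \cite{HuKu}.
We also show there that, among solvable or linear quotients, the virtually polycyclic ones are exactly those for which the main theorem holds.

\section{Preliminaries}\label{Sec2}

Throughout, $p$ is a prime, and ``of $p$-power index'' includes ``of finite index''.
A subgroup $H$ of a group $G$ is \emph{separable} if, for each $g\in G\setminus H$, there is a normal subgroup $N$ of finite index such that $g\notin HN$.
We will often use the following observation.
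If $G_2\unlhd G_1\unlhd G$ and both indices are powers of $p$, then the intersection of the conjugates of $G_2$ is a normal subgroup of $G$ of $p$-power index.

\subsection{Polycyclic groups}

We need the following known results.

\begin{thm}\label{ThmPoly}
Let $Q$ be a virtually polycyclic group.
\begin{itemize}
\item[(1)] The group $Q$ is finitely presented and the ring $\F_pQ$ is Noetherian (Hall \cite{Hall54}).
\item[(2)] Every subgroup of $Q$ is separable (Mal'cev \cite{Mal}).
\item[(3)] The group $Q$ has a finite index subgroup which is residually $p$ (Shmel'kin \cite{Shm}).
\end{itemize}
\end{thm}

\begin{thm}\label{ThmAbPoly}
Let $\Gamma$ be a finitely generated group with an abelian normal subgroup $A$ such that $\Gamma/A$ is virtually polycyclic.
\begin{itemize}
\item[(1)] The group $\Gamma$ is residually finite (Jategaonkar \cite{Jat}, Roseblade \cite{Ros73,Ros76}).
\item[(2)] The group $\Gamma$ has a residually nilpotent subgroup of finite index (Segal \cite{Seg}).
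\end{itemize}
\end{thm}

We denote by $I(Q)$ the augmentation ideal of $\F_pQ$.
Part (2) of Theorem \ref{ThmAbPoly} will be used in the following form.

\begin{lem}\label{LemSegal}
Let $Q$ be virtually polycyclic and let $M$ be a finitely generated $\F_pQ$-module.
Then $Q$ has a finite index subgroup $Q_0$ such that $\bigcap_{n}I(Q_0)^nM=0$.
\end{lem}

\begin{proof}
By Theorem \ref{ThmAbPoly}\,(2), the group $M\rtimes Q$ has a residually nilpotent normal subgroup $R$ of finite index.
Set $M_0=M\cap R$, and let $Q_0$ consist of the elements of $Q\cap R$ that act trivially on the finite module $M/M_0$.
Then $I(Q_0)M\subseteq M_0$.
Moreover, $I(Q_0)^nM_0$ is spanned by iterated commutators of one element of $M_0$ with $n$ elements of $Q_0$, so it lies in the term $\gamma_{n+1}(R)$ of the lower central series.
Hence $I(Q_0)^{n+1}M\subseteq\gamma_{n+1}(R)$ for all $n$, and the lemma follows.
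\end{proof}

\subsection{$p$-nilpotent groups}

A finite group is \emph{$p$-nilpotent} if it has a normal subgroup of order prime to $p$ and of $p$-power index.
This property passes to subgroups and to quotients.
A virtually polycyclic group is called \emph{$p$-nilpotent} if all its finite quotients are $p$-nilpotent.
Its finite index subgroups are then $p$-nilpotent as well.

The two lemmas below are standard ingredients of the Artin--Rees theory for group rings (see Roseblade \cite{Ros76}).
We include their proofs.

\begin{lem}\label{LemPnil}
Every virtually polycyclic group $Q$ has a $p$-nilpotent subgroup of finite index.
\end{lem}

\begin{proof}
We can assume that $Q$ is polycyclic.
Let $A_1,\dots,A_r$ be the factors of its derived series, and let $Q^*$ be the kernel of the action of $Q$ on the finite group $\bigoplus_iA_i/pA_i$.
It suffices to show that $Q^*/N$ is $p$-nilpotent whenever $N\le Q^*$ is normal and of finite index in $Q$.

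Let $O$ be the subgroup generated by the elements of $Q^*/N$ of order prime to $p$.
It is normal and of $p$-power index in $Q^*/N$, and we must show that its order is prime to $p$.
An automorphism of a finite $p$-group that has order prime to $p$ and is trivial on the Frattini quotient is trivial.
So $O$ centralizes the Sylow $p$-subgroup of each factor of the derived series of $Q/N$.
Hence $O$ has a series of normal subgroups in which each factor either has order prime to $p$ or is a central $p$-group.

Let $L'\le L$ be consecutive terms of this series such that $O/L$ has order prime to $p$ and $L/L'$ is a central $p$-group.
By the Schur--Zassenhaus theorem, $L/L'$ is a direct factor of $O/L'$.
Since $O$ is generated by elements of order prime to $p$, we get $L=L'$.
Going down the series, we conclude that the order of $O$ is prime to $p$.
\end{proof}

\begin{lem}\label{LemSep}
Let $\Gamma$ be a finitely generated group, and let $A$ be a normal elementary abelian $p$-subgroup such that $\Gamma/A$ is virtually polycyclic and $p$-nilpotent.
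Let $B\le A$ be a finite normal subgroup of $\Gamma$ on which $\Gamma$ acts through a $p$-group.
Then $\Gamma$ has a normal subgroup $N$ of $p$-power index such that $N\cap B=1$.
\end{lem}

\begin{proof}
By Theorem \ref{ThmAbPoly}\,(1), there is a finite quotient $\bar\Gamma$ of $\Gamma$ in which $B$ embeds.
Let $\bar A$ and $\bar B$ be the images of $A$ and $B$.
Since $\bar\Gamma/\bar A$ is $p$-nilpotent, there is a normal subgroup $L\supseteq\bar A$ of $p$-power index in $\bar\Gamma$ such that $L/\bar A$ has order prime to $p$.
By the Schur--Zassenhaus theorem, $L=\bar A\rtimes O$, where $O$ has order prime to $p$.

By Maschke's theorem, $\bar A=C\times D$, where $C$ is the centralizer of $O$ in $\bar A$ and $D$ is $O$-invariant.
Thus $L=C\times(D\rtimes O)$.
Let $R$ be the smallest normal subgroup of $L$ of $p$-power index.
It is characteristic in $L$, hence normal and of $p$-power index in $\bar\Gamma$.
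It is contained in $D\rtimes O$, hence $R\cap C=1$.
Finally, $O$ acts on $\bar B$ through a $p$-group, hence trivially, and therefore $\bar B\le C$.
So we can take for $N$ the preimage of $R$ in $\Gamma$.
\end{proof}

\subsection{$p$-projective groups}

We say that a group $K$ is \emph{$p$-projective} if, for every epimorphism $E\to P$ of finite $p$-groups, every homomorphism $K\to P$ lifts to a homomorphism $K\to E$.
Recall that $K$ is \emph{parafree} if it is residually nilpotent and there is a free group $F$ such that $K/\gamma_n(K)\simeq F/\gamma_n(F)$ for all $n$.

\begin{lem}\label{LemExamples}
\begin{itemize}
\item[(1)] Free groups and parafree groups are $p$-projective and residually $p$.
\item[(2)] If $H_2(K;\F_p)=0$, then $K$ is $p$-projective.
\end{itemize}
\end{lem}

\begin{proof}
Let $K$ be parafree, which includes the case where $K$ is free.
Free nilpotent groups are residually $p$ (see Gruenberg \cite{Gru}), hence so is $K$.
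If $\gamma_n(E)=1$, then a homomorphism $K\to P$ factors through the free nilpotent group $K/\gamma_n(K)$, and we lift it to $E$ by lifting the images of a basis.
This proves (1).

An epimorphism of finite $p$-groups is a composite of epimorphisms with central kernels of order $p$.
The obstruction to lifting along each of them lies in $H^2(K;\F_p)$, which is the dual of $H_2(K;\F_p)$.
This proves (2).
\end{proof}

For a group $K$ we set $\Phi(K)=K^p[K,K]$, so that $K/\Phi(K)=H_1(K;\F_p)$.
The \emph{lower $p$-central series} is defined by $\lambda_1(K)=K$ and $\lambda_{n+1}(K)=\lambda_n(K)^p\,[\lambda_n(K),K]$.

\begin{lem}\label{LemGen}
If the image of $Y\subseteq K$ spans $K/\Phi(K)$, then $K=\langle Y\rangle\,\lambda_n(K)$ for all $n$.
\end{lem}

\begin{proof}
The group $K/\lambda_n(K)$ is nilpotent, and its exponent divides $p^{n-1}$.
Its abelianization is generated by $Y$ modulo $p$-th powers, hence, having $p$-power exponent, it is generated by $Y$.
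A subset of a nilpotent group that generates the abelianization generates the group.
\end{proof}

\section{Residual finiteness of free-by-polycyclic groups}\label{Sec3}

Let $G$ be a finitely generated group, and let $K$ be a normal subgroup such that $Q=G/K$ is virtually polycyclic.
Conjugation makes $M=K/\Phi(K)$ into an $\F_pQ$-module.
Since $G$ is finitely generated and $Q$ is finitely presented, $K$ is the normal closure in $G$ of a finite set.
So $M$ is a finitely generated module.

We say that the pair $(G,K)$ is \emph{$p$-adapted} if $Q$ is $p$-nilpotent and residually $p$, and $\bigcap_nI(Q)^nM=0$.
This can always be arranged in a finite index subgroup.

\begin{lem}\label{LemAdapted}
There is a finite index subgroup $G_0$ of $G$ containing $K$ such that $(G_0,K)$ is $p$-adapted.
\end{lem}

\begin{proof}
Each of the three conditions holds for some finite index subgroup of $Q$, by Lemma \ref{LemPnil}, Theorem \ref{ThmPoly}\,(3) and Lemma \ref{LemSegal}.
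Each of them passes to further finite index subgroups.
We take for $G_0$ the preimage of the intersection of these three subgroups.
\end{proof}

A homomorphism $f$ from $K$ to a finite $p$-group is called \emph{continuous} if there is a normal subgroup $N$ of $G$, of $p$-power index, such that $K\cap N\subseteq\Ker(f)$.
We will deduce Theorem \ref{ThmMain} from the next statement, which says that the continuous homomorphisms are dense.

\begin{prop}\label{PropApprox}
Assume that $(G,K)$ is $p$-adapted and that $K$ is $p$-projective.
Let $f:K\to P$ be a homomorphism to a finite $p$-group, and let $X$ be a finite subset of $K$.
Then there is a continuous homomorphism $f':K\to P$ that agrees with $f$ on $X$.
\end{prop}

We keep the hypotheses of Proposition \ref{PropApprox} in the next three lemmas.
Elements $y_1,\dots,y_r$ of $K$ will be called \emph{independent} if their images in $M$ are linearly independent.
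We start with a target of order $p$.

\begin{lem}\label{LemDegOne}
Let $Z$ be a group of order $p$, let $y_1,\dots,y_r\in K$ be independent, and let $z_1,\dots,z_r\in Z$.
Then there is a continuous homomorphism $\chi:K\to Z$ such that $\chi(y_i)=z_i$ for all $i$.
\end{lem}

\begin{proof}
Set $I=I(Q)$.
The images of the $y_i$ span a finite subspace of $M$, and $\bigcap_nI^nM=0$.
So we can choose $n$ such that they remain linearly independent in $B=M/I^nM$.
There is then a homomorphism $\chi:K\to Z$ that factors through $B$ and sends $y_i$ to $z_i$ for all $i$.

Since $Q$ is finitely generated, the ring $\F_pQ/I^n$ is finite, hence $B$ is finite.
The elements of $Q$ act unipotently on $B$, hence $Q$ acts through a $p$-group.
Let $K_n$ be the preimage of $I^nM$ in $K$, which is normal in $G$.
We apply Lemma \ref{LemSep} to $\Gamma=G/K_n$ with $A=B=K/K_n$.
This gives a normal subgroup $N$ of $G$, of $p$-power index, such that $K\cap N=K_n$.
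So $\chi$ is continuous.
\end{proof}

The following lemma is the heart of the proof.
It turns an arbitrary lift into a continuous one.

\begin{lem}\label{LemLift}
Let $\pi:E\to P$ be an epimorphism of finite $p$-groups whose kernel $Z$ is central and of order $p$.
Then every continuous homomorphism $f:K\to P$ lifts to a continuous homomorphism $\tilde f:K\to E$.
\end{lem}

\begin{proof}
Choose a normal subgroup $N$ of $G$, of $p$-power index, such that $K\cap N\subseteq\Ker(f)$.
Set $G_1=KN$.
This subgroup is normal and of $p$-power index in $G$, and in particular it is finitely generated.
Since $G_1/N\simeq K/(K\cap N)$, the map $f$ extends to a homomorphism $f_1:G_1\to P$.
Consider the groups
\[
\tilde G=\{(g,e)\in G_1\times E\mid f_1(g)=\pi(e)\}\,,\qquad
\tilde K=\{(g,e)\in\tilde G\mid g\in K\}\,.
\]
We identify $Z$ with $\{1\}\times Z$.
Then $\tilde G$ is a central extension of $G_1$ by $Z$, hence it is finitely generated.
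The subgroup $\tilde K$ is normal, and $\tilde G/\tilde K\simeq G_1/K$ is virtually polycyclic and $p$-nilpotent.

Since $K$ is $p$-projective, $f$ has a lift $\ell:K\to E$, which need not be continuous.
Because $Z$ is central in $E$, the map
\[
\tilde K\to Z\,,\qquad (k,e)\mapsto\ell(k)^{-1}e\,,
\]
is a homomorphism, and it restricts to the identity on $Z$.
It follows that
\begin{equation}\label{EqSplit}
Z\cap\Phi(\tilde K)=1\,.
\end{equation}

Now apply Lemma \ref{LemSep} to $\Gamma=\tilde G/\Phi(\tilde K)$, with $A=\tilde K/\Phi(\tilde K)$ and with $B$ the image of $Z$.
In view of \eqref{EqSplit}, we obtain a normal subgroup $\tilde N$ of $\tilde G$, of $p$-power index, that contains $\Phi(\tilde K)$ and meets $Z$ trivially.
The group $\tilde K/(\tilde K\cap\tilde N)$ is elementary abelian, and $Z$ embeds in it.
Hence there is a homomorphism $\rho:\tilde K\to Z$ which is the identity on $Z$ and is trivial on $\tilde K\cap\tilde N$.

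The map $\tilde K\to E$, $(k,e)\mapsto e\,\rho(k,e)^{-1}$, is a homomorphism and is trivial on $Z$.
So it induces a homomorphism $\tilde f:K\to E$, and $\pi\circ\tilde f=f$.

It remains to check that $\tilde f$ is continuous.
Let $N_1=\{g\in G_1\mid(g,1)\in\tilde N\}$.
This is the image in $G_1$ of the intersection of $\tilde N$ with the kernel of the projection $\tilde G\to E$.
So it is normal and of $p$-power index in $G_1$, and therefore it contains a normal subgroup of $G$ of $p$-power index.
For $k\in K\cap N_1$ we have $(k,1)\in\tilde K\cap\tilde N$, hence $\tilde f(k)=\rho(k,1)^{-1}=1$.
\end{proof}

\begin{lem}\label{LemValues}
Let $P$ be a finite $p$-group, let $y_1,\dots,y_r\in K$ be independent, and let $a_1,\dots,a_r\in P$.
Then there is a continuous homomorphism $K\to P$ that sends $y_i$ to $a_i$ for all $i$.
\end{lem}

\begin{proof}
We use induction on the order of $P$, the case $P=1$ being trivial.
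Let $Z$ be a central subgroup of $P$ of order $p$.
By induction, there is a continuous homomorphism $K\to P/Z$ that sends $y_i$ to $a_iZ$ for all $i$.
By Lemma \ref{LemLift}, it has a continuous lift $\tilde f:K\to P$.
The elements $z_i=\tilde f(y_i)^{-1}a_i$ belong to $Z$.
By Lemma \ref{LemDegOne}, there is a continuous homomorphism $\chi:K\to Z$ such that $\chi(y_i)=z_i$ for all $i$.
Then $k\mapsto\tilde f(k)\chi(k)$ is a continuous homomorphism with the required values.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropApprox}]
Choose $n$ such that $\lambda_n(P)=1$.
Then every homomorphism $K\to P$ is trivial on $\lambda_n(K)$.
Let $Y$ be a subset of $K$ that maps bijectively onto a basis of the vector space $M$.
By Lemma \ref{LemGen}, there are distinct elements $y_1,\dots,y_r\in Y$ such that
\[
X\subseteq\langle y_1,\dots,y_r\rangle\,\lambda_n(K)\,.
\]
By Lemma \ref{LemValues}, there is a continuous homomorphism $f':K\to P$ such that $f'(y_i)=f(y_i)$ for all $i$.
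It agrees with $f$ on $X$.
\end{proof}

\begin{thm}\label{ThmGeneral}
Let $G$ be a finitely generated group, and let $K$ be a normal subgroup such that $G/K$ is virtually polycyclic.
If $K$ is $p$-projective and residually $p$, then $G$ has a finite index subgroup which is residually $p$.
This applies when $K$ is parafree, and when $K$ is residually $p$ and $H_2(K;\F_p)=0$.
\end{thm}

\begin{proof}
By Lemma \ref{LemAdapted}, we can assume that $(G,K)$ is $p$-adapted, and we show that $G$ is then residually $p$.
Let $g\in G\setminus\{1\}$.
If $g\notin K$, then $g$ survives in a finite $p$-quotient of $G/K$.
If $g\in K$, then there is a homomorphism $f$ from $K$ to a finite $p$-group such that $f(g)\neq1$.
By Proposition \ref{PropApprox}, we can take $f$ continuous.
So $g$ lies outside some normal subgroup of $G$ of $p$-power index.
The last assertion follows from Lemma \ref{LemExamples}.
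\end{proof}

Free groups satisfy the hypotheses of Theorem \ref{ThmGeneral} for all primes, and this gives the announced result.

\begin{thm}\label{ThmMain}
Every finitely generated free-by-polycyclic group is residually finite.
More precisely, for every prime $p$, it has a finite index subgroup which is residually $p$.
\end{thm}

\begin{rem}
\begin{itemize}
\item[(1)]
Finitely generated residually finite groups are Hopfian.
So Theorem \ref{ThmMain} also shows that finitely generated free-by-polycyclic groups are Hopfian.
\item[(2)]
Segal's theorem is not needed for residual finiteness alone.
If ``of $p$-power index'' is replaced by ``of finite index'' in the definition of continuity, then Lemmas \ref{LemDegOne} and \ref{LemLift} hold without assuming that $(G,K)$ is $p$-adapted.
One applies Theorem \ref{ThmAbPoly}\,(1) directly to $G/\Phi(K)$ and to $\tilde G/\Phi(\tilde K)$, in place of Lemma \ref{LemSep}.
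\item[(3)]
In Theorem \ref{ThmGeneral} it is not enough to assume that $K$ is residually $p$.
If $L$ is a non-abelian finite $p$-group, then the base group of $L\wr\Z$ is residually $p$, but $L\wr\Z$ is not residually finite (see Gruenberg \cite{Gru}).
\end{itemize}
\end{rem}

\section{Goodness}\label{Sec4}

Let $\widehat G$ and $\widehat G_p$ denote the profinite completion and the pro-$p$ completion of a group $G$.
Following Serre \cite[I.2.6]{Ser}, we say that $G$ is \emph{good} if the map $H^*(\widehat G;V)\to H^*(G;V)$ is an isomorphism for every finite $G$-module $V$.
We say that $G$ is \emph{cohomologically $p$-complete} if the map $H^*(\widehat G_p;\F_p)\to H^*(G;\F_p)$ is an isomorphism.
As in \cite{Ser}, we will obtain these properties by showing that cohomology classes vanish on suitable finite index subgroups.

\begin{lem}\label{LemExt}
Let $Q$ be virtually polycyclic and $p$-nilpotent, let $M$ be a finitely generated $\F_pQ$-module, and let $j\ge1$.
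Then each $\xi\in\Ext^j_{\F_pQ}(M,\F_p)$ restricts to zero in $\Ext^j_{\F_pQ_1}(M,\F_p)$ for some normal subgroup $Q_1$ of $Q$ of $p$-power index.
\end{lem}

\begin{proof}
Assume first that $j=1$.
Then $\xi$ is represented by an extension $0\to B\to A\to M\to0$, where $B=\F_p$ and $A$ is a finitely generated module.
By Lemma \ref{LemSep}, the group $A\rtimes Q$ has a normal subgroup $N$ of $p$-power index such that $N\cap B=1$.
The subgroup $Q_1=Q\cap N$ acts trivially on $A/(A\cap N)$, and $B$ embeds in this vector space.
A linear retraction of $A/(A\cap N)$ onto $B$ therefore splits the extension over $Q_1$.

Assume now that $j\ge2$, and choose an exact sequence
\[
0\to M'\to(\F_pQ)^r\to M\to0\,.
\]
The module $M'$ is finitely generated, because $\F_pQ$ is Noetherian.
For every subgroup $Q_1$ of $Q$, the middle term is a free $\F_pQ_1$-module.
So we have isomorphisms $\Ext^{j-1}_{\F_pQ_1}(M',\F_p)\simeq\Ext^j_{\F_pQ_1}(M,\F_p)$, which are compatible with restriction.
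We conclude by induction on $j$.
\end{proof}

\begin{lem}\label{LemDie}
Let $G$ be a finitely generated group with a free normal subgroup $K$ such that $Q=G/K$ is virtually polycyclic and $p$-nilpotent.
Let $j\ge1$.
Then each $c\in H^j(G;\F_p)$ restricts to zero on some normal subgroup of $G$ of $p$-power index.
\end{lem}

\begin{proof}
If $j=1$, we take the kernel of $c$.
Let $j\ge2$, and let $M=K/\Phi(K)$, which is a finitely generated $\F_pQ$-module.
Since $K$ is free, the Lyndon--Hochschild--Serre spectral sequence has only two non-zero rows.
Moreover, $H^1(K;\F_p)=\Hom(M,\F_p)$.
So, for every subgroup $G_1\supseteq K$ with image $Q_1$ in $Q$, we have an exact sequence
\[
H^j(Q_1;\F_p)\to H^j(G_1;\F_p)\to H^{j-1}\big(Q_1;\Hom(M,\F_p)\big)=\Ext^{j-1}_{\F_pQ_1}(M,\F_p)\,,
\]
and these sequences are compatible with restriction.

By Lemma \ref{LemExt}, we can choose $Q_1$ normal and of $p$-power index in $Q$ such that the restriction of $c$ to $G_1$ comes from a class in $H^j(Q_1;\F_p)$.
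By Lemma \ref{LemExt} applied to $Q_1$ and to the trivial module, this class vanishes on a normal subgroup $Q_2$ of $Q_1$ of $p$-power index.
Then $c$ vanishes on the preimage of $Q_2$, which contains a normal subgroup of $G$ of $p$-power index.
\end{proof}

\begin{thm}\label{ThmGood}
Every finitely generated free-by-polycyclic group is good.
For every prime $p$, it has a finite index subgroup which is both residually $p$ and cohomologically $p$-complete.
\end{thm}

\begin{proof}
Let $K$ be a free normal subgroup of $G$ such that $G/K$ is virtually polycyclic.
Let $V$ be a finite $G$-module, and let $N$ run over the finite index normal subgroups of $G$.
We claim that
\begin{equation}\label{EqLim}
\varinjlim_NH^j(N;V)=0\quad\text{for all }j\ge1\,.
\end{equation}
We can restrict to subgroups $N$ that act trivially on $V$.
By the long exact sequence in cohomology, it then suffices to treat the case $V=\F_p$, for each prime $p$.
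By Lemma \ref{LemPnil}, we can further restrict to those $N$ for which $N/(N\cap K)$ is $p$-nilpotent.
Such an $N$ is finitely generated and $N\cap K$ is free, so \eqref{EqLim} follows from Lemma \ref{LemDie}.

Now take the direct limit over $N$ of the spectral sequences
\[
H^i\big(G/N;H^j(N;V)\big)\Longrightarrow H^{i+j}(G;V)\,.
\]
Its second page is $H^i\big(\widehat G;\varinjlim_NH^j(N;V)\big)$, by \cite[I.2.2, Proposition 8]{Ser}.
By \eqref{EqLim}, only the row $j=0$ is non-zero.
Hence $H^*(\widehat G;V)\to H^*(G;V)$ is an isomorphism.

For the second assertion, we replace $G$ by the subgroup $G_0$ of Lemma \ref{LemAdapted}.
It is residually $p$, by the proof of Theorem \ref{ThmGeneral}.
Lemma \ref{LemDie} applies to each of its normal subgroups of $p$-power index.
So \eqref{EqLim} holds for $V=\F_p$ when $N$ runs over these subgroups only, and the same spectral sequence argument shows that $G_0$ is cohomologically $p$-complete.
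\end{proof}

\section{Separability}\label{Sec5}

Proposition \ref{PropApprox} also allows us to separate subgroups.

\begin{thm}\label{ThmSep}
Let $G$ be a finitely generated group with a free normal subgroup $K$ such that $G/K$ is virtually polycyclic.
Let $H$ be a subgroup of $G$ such that $H\cap K$ is either cyclic or a finitely generated retract of $K$.
Then $H$ is separable in $G$.
In particular, every virtually polycyclic subgroup of $G$ is separable.
\end{thm}

\begin{proof}
Set $C=H\cap K$, and let $g\in G\setminus H$.
If $g\notin HK$, then we can separate $g$ from $H$ in a finite quotient of $G/K$, by Theorem \ref{ThmPoly}\,(2).
Otherwise, after multiplying $g$ on the left by an element of $H$, we can assume that $g\in K\setminus C$.

We first find a prime $p$ and a homomorphism $f$ from $K$ to a finite $p$-group such that $f(g)\notin f(C)$.
Recall that $K$ is residually $p$ for all $p$.

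Suppose that there is a retraction $r:K\to C$.
Then $g\neq r(g)$, so we can choose $f_0$, with values in a finite $p$-group, such that $f_0(g)\neq f_0(r(g))$.
The map $f=(f_0,f_0\circ r)$ sends $C$ into the diagonal and sends $g$ outside it.

Suppose that $C$ is infinite cyclic.
Write $C=\langle u^m\rangle$, where $m\ge1$ and $\langle u\rangle$ is the centralizer of $C$ in $K$.
If $g\notin\langle u\rangle$, we choose $f$ such that $f([g,u])\neq1$.
If $g=u^j$, then $m$ does not divide $j$, so some prime power $p^e$ divides $m$ but not $j$.
In this case we choose $f$ such that $f(u^{p^{e-1}})\neq1$.
Then $p^e$ divides the order of $f(u)$, and $f(g)\notin f(C)$.

Let $G_0$ be given by Lemma \ref{LemAdapted} for the prime $p$.
We apply Proposition \ref{PropApprox} to $(G_0,K)$, to $f$, and to a finite set consisting of $g$ and of generators of $C$.
This shows that $g\notin CN$ for some finite index subgroup $N$, which we can take normal in $G$.

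The subgroup $H_1=C(H\cap N)$ has finite index in $H$, and $H\cap H_1K=H_1$.
By Theorem \ref{ThmPoly}\,(2), applied to $H_1K/K$ and to representatives of the non-trivial cosets of $H_1$ in $H$, there is a finite index normal subgroup $L\supseteq K$ of $G$ such that $H\cap L\subseteq H_1$.
Suppose that $g=hn$ with $h\in H$ and $n\in N\cap L$.
Since $g\in K\subseteq L$, we have $h\in H\cap L\subseteq CN$.
Hence $g\in CN$, which is a contradiction.
So $g\notin H(N\cap L)$.

Finally, if $H$ is virtually polycyclic, then the free group $H\cap K$ is cyclic.
\end{proof}

We end by showing that the hypothesis on the quotient in Theorem \ref{ThmMain} is sharp within two large classes of groups.

\begin{thm}\label{ThmSharp}
Let $Q$ be a finitely generated group which is virtually solvable or linear over a field.
Then every finitely generated extension of a free group by $Q$ is residually finite if and only if $Q$ is virtually polycyclic.
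\end{thm}

\begin{proof}
One implication is Theorem \ref{ThmMain}.
For the other, let $H$ be a subgroup of $Q$, and let $F$ be the free group with basis $\{z_{qH}\mid qH\in Q/H\}$.
The group $Q$ permutes this basis, and $G=F\rtimes Q$ is generated by $Q$ and $z_H$.
By hypothesis $G$ is residually finite, so the centralizer of $z_H$ is separable in $G$.
Its intersection with $Q$ is $H$, hence $H$ is separable in $Q$.

Thus all subgroups of $Q$ are separable, and this property passes to subgroups of $Q$.
It fails in the free group of rank two, which has quotients that are not residually finite.
So, if $Q$ is linear, then it is virtually solvable by the Tits alternative \cite{Tits}.
By Jeanes--Wilson \cite{JeWi}, a finitely generated solvable group in which all subgroups are separable is polycyclic.
Hence $Q$ is virtually polycyclic.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGL} B. Baumslag, N. Gupta, F. Levin, \emph{Residual finiteness of cyclic extensions of certain free products}, Bull. Austral. Math. Soc. 19 (1978).

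\bibitem{Bau71} G. Baumslag, \emph{Finitely generated cyclic extensions of free groups are residually finite}, Bull. Austral. Math. Soc. 5 (1971), 87--94.

\bibitem{Bau72} G. Baumslag, \emph{A non-cyclic, locally free, free-by-cyclic group all of whose finite factor groups are cyclic}, Bull. Austral. Math. Soc. 6 (1972), 313--314.

\bibitem{Bol} J. Boler, \emph{A note on the Hopficity of finitely generated free-by-nilpotent groups}, Canad. Math. Bull. 20 (1977).

\bibitem{BoSa} A. Borisov, M. Sapir, \emph{Polynomial maps over finite fields and residual finiteness of mapping tori of group endomorphisms}, Invent. Math. 160 (2005), 341--356.

\bibitem{DHKT} F. Dahmani, S. Hughes, M. Kudlinska, N. Touikan, \emph{Free-by-cyclic groups are conjugacy separable}, arXiv:2509.22346.

\bibitem{Gru} K. W. Gruenberg, \emph{Residual properties of infinite soluble groups}, Proc. London Math. Soc. (3) 7 (1957), 29--62.

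\bibitem{Hall54} P. Hall, \emph{Finiteness conditions for soluble groups}, Proc. London Math. Soc. (3) 4 (1954), 419--436.

\bibitem{Hall59} P. Hall, \emph{On the finiteness of certain soluble groups}, Proc. London Math. Soc. (3) 9 (1959), 595--622.

\bibitem{HuKu} S. Hughes, M. Kudlinska, \emph{On profinite rigidity amongst free-by-cyclic groups I: the generic case}, arXiv:2303.16834.

\bibitem{JaSc} K. Jankiewicz, K. Schreve, \emph{Profinite properties of algebraically clean graphs of free groups}, arXiv:2312.15115.

\bibitem{Jat} A. V. Jategaonkar, \emph{Integral group rings of polycyclic-by-finite groups}, J. Pure Appl. Algebra 4 (1974), 337--343.

\bibitem{JeWi} S. C. Jeanes, J. S. Wilson, \emph{On finitely generated groups with many profinite-closed subgroups}, Arch. Math. (Basel) 31 (1978), 120--122.

\bibitem{Koc} D. H. Kochloukova, \emph{On subdirect products of type $FP_m$ of limit groups}, J. Group Theory 13 (2010), 1--19.

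\bibitem{Lin} M. Linton, \emph{Embedding finitely generated free-by-cyclic groups in \{finitely generated free\}-by-cyclic groups}, arXiv:2510.10178.

\bibitem{Mal} A. I. Mal'cev, \emph{On homomorphisms onto finite groups}, Ivanov. Gos. Ped. Inst. Uchen. Zap. 18 (1958), 49--60.

\bibitem{Ros73} J. E. Roseblade, \emph{Group rings of polycyclic groups}, J. Pure Appl. Algebra 3 (1973), 307--328.

\bibitem{Ros76} J. E. Roseblade, \emph{Applications of the Artin--Rees lemma to group rings}, Symposia Mathematica 17 (1976), 471--478.

\bibitem{Seg} D. Segal, \emph{On abelian-by-polycyclic groups}, J. London Math. Soc. (2) 11 (1975), 445--452.

\bibitem{Ser} J.-P. Serre, \emph{Galois cohomology}, Springer, Berlin, 1997.

\bibitem{Shm} A. L. Shmel'kin, \emph{Polycyclic groups}, Sibirsk. Mat. Zh. 9 (1968), 234--235.

\bibitem{Sta} J. Stallings, \emph{Homology and central series of groups}, J. Algebra 2 (1965), 170--181.

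\bibitem{Tits} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra 20 (1972), 250--270.

\bibitem{Wong} P. C. Wong, \emph{On cyclic extensions of parafree groups}, Bull. Austral. Math. Soc. (1980).

\end{thebibliography}

\end{document}
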